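\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ADNB}{{\bf ADNB}}

\begin{document}

\title{A Strongly Polynomial $\tilde O(mn)$ Algorithm for the\\
Arrow-Debreu Nash Bargaining Game and Its Feasibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Vazirani gave a combinatorial, weakly polynomial algorithm that decides whether an Arrow-Debreu Nash bargaining game is feasible and, if so, solves it. We give a deterministic strongly polynomial algorithm for both tasks that needs only $O(n\log^3 n)$ shortest path computations. Its running time is $O(n(m+n\log n)\log^3 n)$, where $n$ counts agents and goods and $m$ counts nonzero utilities. The output is an exact solution with its prices, or a proof of infeasibility. The same bound holds when the agents have unequal bargaining powers, and when goods reach them through a network with gains.
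\end{abstract}

\section{Introduction}

Nash bargaining \cite{Nash} and market equilibrium are two classical ways of dividing goods among agents with linear utilities. Vazirani \cite{Vaz} began the algorithmic study of the first in the setting of the Arrow-Debreu model, and called the resulting game \ADNB. Its convex program differs from the Eisenberg-Gale program only in that a disagreement utility is subtracted inside each logarithm. Because of this change the program can be infeasible, and raising a price can increase the money that an agent has left to spend.

The main theorem of \cite{Vaz} solves the decision and search versions of the game with
\[ O\bigl(|B|^4|G|\,(\log |B|+|B|\log U+\log C+|G|\log\mu)\bigr) \]
max-flow computations. Here $B$ and $G$ are the sets of agents and goods, $U$ and $C$ bound the utilities and disagreement utilities, and $1/\mu$ is a lower bound on the initial prices. The paper asks for a strongly polynomial algorithm. We give one whose cost is close to that of one shortest path computation per agent and good. Let $n=|B|+|G|$, and let $m$ be the number of nonzero utilities.

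\begin{theorem}\label{thm.adnb}
A deterministic strongly polynomial algorithm solves \ADNB, with arbitrary bargaining powers, in $O(n(m+n\log n)\log^3 n)$ arithmetic operations and comparisons. It returns the exact bargaining solution with its prices, or a proof that the game is infeasible.
\end{theorem}

\subsection{Earlier algorithms}

The closest earlier work is by V\'egh \cite{V14}. He observed that \ADNB\ is a concave generalized flow problem, and solved its nonsymmetric version \cite{Kalai} in time
\[ O\bigl(m(m+n\log n)(n\log(nUR)+\log C)\bigr), \]
where $R$ is the largest bargaining power. The bound of Theorem~\ref{thm.adnb} does not depend on the numbers, and it is smaller by a factor of $m/\log^2 n$ even when they are all bounded. Jiang, Li, Sidford and Zhang \cite{JLSZ} recently gave a randomized interior point method for such flow problems. It reaches accuracy $\delta$ in time $\tilde O((n\sqrt m+m)\log(W/\delta))$, where $W$ depends on the numerical data.

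Strongly polynomial algorithms are known for several neighboring problems. With zero disagreement utilities the game is a linear Fisher market, which Orlin \cite{O10} solved in $O(n^4\log n)$ time; see also \cite{V16}. Linear exchange markets are treated in \cite{GV} and Arctic auctions in \cite{GTV}. Feasibility of \ADNB\ is a generalized flow question, for which V\'egh \cite{V17} gave a strongly polynomial algorithm, and Olver and V\'egh \cite{OV} obtained the bound $O(mn(m+n\log n)\log(n^2/m))$. Linear programming in general now has strongly polynomial algorithms, of very high degree; see \cite{LTF} and the work of OpenAI discussed there.

\subsection{Rescaling an integral flow}

The outer structure of our algorithm is borrowed. Scaling with contraction of arcs that carry much flow is due to Orlin \cite{O93}, and skipping idle scales appears in \cite{O93,O10,V16,GV}. We use safe prices, and flows that are integral when measured in money, as Olver and V\'egh do \cite{OV}. Safe prices are also close to the feasible prices of \cite{Vaz}. Treating gains through ordinary minimum cost flows goes back to Truemper \cite{Tru}.

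The difficulty is that a change of prices changes the money value of every supply and demand. If the integral flow is left as it is, a demand of $D$ costs about $D$ augmentations each time its price doubles. We instead rescale the flow along with the prices and round it again. Three ideas make this affordable.

First, the two ends of a path may be rescaled by different factors. We show that the resulting losses total a small fraction of the number of augmentations just made, so repairing them costs a geometric series (Lemmas~\ref{lem.convert} and~\ref{lem.repair}).

Second, rounding disturbs every node whose price has moved, however slightly. We fill all relevant nodes to a common level, chosen so that the nodes well below that level pay for the nodes near it (Lemma~\ref{lem.psi}). The level is found by a doubling argument of the kind used for lazy updates in \cite{CLS}.

Third, an agent whose bargaining power is huge compared with the current scale can send and take back flow many times without coming closer to a contraction. A second potential function limits this (Lemma~\ref{lem.phi}). A divide and conquer procedure finds the next scale at which such agents interact, using $O(\log n)$ shortest path computations (Lemma~\ref{lem.delta}).

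\section{The Game ADNB and its Extension to Networks}\label{sec.game}

In \ADNB\ there is one unit of each good $j\in G$. Agent $i\in B$ has utility $u_{ij}\ge0$ per unit of $j$, a disagreement utility $c_i$, and a bargaining power $w_i>0$; in \cite{Vaz} all $w_i$ are 1. The game is feasible if some allocation $x$ has $\sum_j u_{ij}x_{ij}>c_i$ for all $i$. Its solution then maximizes $\sum_i w_i\ln(\sum_j u_{ij}x_{ij}-c_i)$.

Contractions destroy the bipartite structure, so we solve a more general problem. A {\em network game} consists of a digraph $(V,E)$ with $n$ nodes and $m$ arcs, gains $\gamma_{uv}>0$, supplies $b_v$ of either sign, and weights $w_v\ge0$. Nodes of positive weight are {\em agents}. The gain of a walk is the product of the gains of its arcs, and no cycle may have gain above 1. The program is
\begin{equation}\label{eq.cp}
\begin{aligned}
\text{maximize}\quad&\textstyle\sum_{v:\,w_v>0}w_v\ln y_v\\
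\text{subject to}\quad&\textstyle y_v=b_v+\sum_{uv\in E}\gamma_{uv}x_{uv}-\sum_{vu\in E}x_{vu}\ \ge 0\quad(v\in V),\qquad x\ge0 .
\end{aligned}
\end{equation}
It is {\em feasible} if the constraints can be met with $y_v>0$ for every agent. Its KKT conditions ask for prices $p\ge0$ such that:
\begin{description}
\item[(K1)] $p_u\ge\gamma_{uv}p_v$ for every arc $uv$. An arc with equality is {\em tight}.
\item[(K2)] If $x_{uv}>0$, then $uv$ is tight.
\item[(K3)] $p_vy_v=w_v$ for every node $v$.
\end{description}
Under (K1), every $x\ge0$ has $p\cdot y\le p\cdot b$, with equality under (K2). Together with $\ln t\le t-1$, this shows that the three conditions imply optimality. It also shows that a vector $\pi\ge0$ satisfying (K1) is a {\em proof of infeasibility} if $b\cdot\pi<0$, or if $b\cdot\pi=0$ and $\pi_v>0$ for some agent.

\begin{theorem}\label{thm.main}
A deterministic strongly polynomial algorithm finds, for any network game, a solution of (\ref{eq.cp}) with prices satisfying (K1)--(K3), or a proof of infeasibility. It uses $O(n(m+n\log n)\log^3 n)$ arithmetic operations and comparisons.
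\end{theorem}

Input numbers are rationals given as pairs of integers. Strong polynomiality includes the requirement that all intermediate numbers have polynomial size. After scaling, we may assume that $b$ and $w$ are integral.

\subsection{The Reduction}

Given an instance of \ADNB, set $b_j=1$ and $w_j=0$ for each good, set $b_i=-c_i$ for each agent, and add an arc $ji$ of gain $u_{ij}$ whenever $u_{ij}>0$. Theorem~\ref{thm.adnb} is this case of Theorem~\ref{thm.main}.

Capacities are removed in the usual way. An arc $uv$ of capacity $\kappa$ becomes a node of supply $\kappa$, with an arc of gain $\gamma_{uv}$ to $v$ and an arc of gain 1 to $u$, and $b_u$ is lowered by $\kappa$. A segment of a separable piecewise-linear concave utility is such an arc. So the game with these utilities, and $N\ge n$ segments in all, is solved in $O(N^2\log^4N)$ operations.

\section{Safe Prices}\label{sec.safe}

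Call $p$ {\em admissible} if it is positive and satisfies (K1). Admissible vectors are closed under scaling and under coordinatewise minimum and maximum. The algorithm minimizes the convex function
\[ F(p)=\sum_v\,(b_vp_v-w_v\ln p_v) \]
over admissible vectors. At a minimizer $p$, the Lagrange multipliers $x$ of (K1) satisfy (K2) and (K3). Equivalently, $(p_ux_{uv})$ is an ordinary flow on the tight arcs with net outflow $b_vp_v-w_v$ at each $v$. One max-flow computation therefore turns a minimizer into a solution of (\ref{eq.cp}).

Let $\Gamma_{uv}$ be the largest gain of a path from $u$ to $v$, with $\Gamma_{vv}=1$ and $\Gamma_{uv}=0$ if there is no path. A pair $uv$ of distinct nodes is a {\em link} of $p$ if $p_u=\Gamma_{uv}p_v$, that is, if a path of tight arcs leads from $u$ to $v$. A set of nodes is {\em closed} if no tight arc enters it.

The algorithm keeps a {\em scale} $T>0$ and admissible prices $p$, and $p/T$ is its estimate of a minimizer. The {\em balance} of $v$ is
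\[ D_v=b_vp_v-Tw_v . \]
The pair $(T,p)$ is {\em safe} if $D(H)=\sum_{v\in H}D_v\ge0$ for every closed set $H$. In particular, it then has $D(V)\ge0$.

The algorithm also keeps a flow $f\ge0$ on links. We write $\nabla f_v$ for inflow minus outflow at $v$, without gains, and call $e_v=D_v+\nabla f_v$ the {\em surplus} of $v$. We write $t^+=\max(t,0)$. In this section we assume that every node has a path to an agent.

\begin{lemma}\label{lem.dominate}
If $(T,p)$ is safe, then $F$ has a minimizer $p^*\le p/T$.
\end{lemma}

\begin{proof}
Let $q\ge p/T$ be admissible, and put $\tau_v=Tq_v/p_v$. Every set $\{v:\tau_v>t\}$ is closed for $p$. By convexity,
\[ F(q)-F(p/T)\ge\frac1T\sum_vD_v(\tau_v-1)=\frac1T\int_1^\infty D(\{v:\tau_v>t\})\,dt\ge0 . \]
Since $F$ is separable, $F(\min(q,p/T))+F(\max(q,p/T))=F(q)+F(p/T)$ for every admissible $q$. Hence $F(\min(q,p/T))\le F(q)$, and it suffices to consider $q\le p/T$. On this domain $F$ tends to infinity when the price of an agent tends to zero, and the prices of the agents bound all other prices from below. So the minimum is attained.
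\end{proof}

\begin{lemma}\label{lem.abundant}
If $(T,p)$ is safe and $f_{uv}>\sum_a e_a^+$, then $uv$ is a link of the minimizer $p^*$ of Lemma~\ref{lem.dominate}.
\end{lemma}

\begin{proof}
Put $\tau_a=Tp^*_a/p_a\le1$. Then $\tau$ is nonincreasing along arcs tight for $p$ and nondecreasing along arcs tight for $p^*$. If the claim fails, then $\tau_u>\tau_v$. Let $H=\{a:\tau_a\le\tau_v\}$. Adding a small multiple of $p$ to $p^*$ on $H$ preserves admissibility, so
\[ 0\le\sum_{a\in H}(b_ap_a-Tw_a/\tau_a)\le D(H). \]
No link of $p$ leaves $H$, and $uv$ enters it. Hence $e(H)\ge f_{uv}$, a contradiction.
\end{proof}

An {\em advance} by a factor $S\ge1$ replaces $(T,p)$ by $(T',p')$, where $T'=ST$ and $p'$ is admissible with $p\le p'\le Sp$. Primes always denote values after an advance. We put $\rho_v=p'_v/p_v$ and call $v$ {\em capped} if $\rho_v=S$. Note that
\begin{equation}\label{eq.mono}
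D'_v\le\rho_vD_v,\qquad\text{with equality if $v$ is capped.}
\end{equation}

\begin{lemma}\label{lem.transfer}
Consider an advance from a safe pair, and a flow $f'$ on the links of $p'$. Suppose that every uncapped node has $e'_v\ge-1/(2n)$, and that every nonempty set of uncapped nodes that is closed for $p'$ contains a node with $e'_v\ge1/2$. Then $(T',p')$ is safe.
\end{lemma}

\begin{proof}
Let $Z$ be the set of capped nodes, and let $H$ be closed for $p'$. If an arc is tight for $p$ and its head is in $Z$, then its tail is in $Z$ and it is tight for $p'$. So $H\cap Z$ is closed for $p$, and $D'(H\cap Z)=S\,D(H\cap Z)\ge0$.

If an arc is tight for $p'$ and its tail is in $Z$, then so is its head. So $H\setminus Z$ is closed for $p'$ and receives no flow. Therefore $D'(H\setminus Z)\ge e'(H\setminus Z)\ge0$.
\end{proof}

\section{Determining Feasibility}\label{sec.feas}

The algorithm of \cite{Vaz} has a separate stage that tests feasibility and finds starting prices. We do both with one auxiliary node, in the manner of the big-$M$ method.

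Assume $n\ge2$. Let $U\ge2$ bound every $|b_v|$ and $w_v$ and the numerators and denominators of all gains. Put $\Omega=(nU)^{n+1}$ and $\varepsilon=\Omega^{-3}$. The Bellman-Ford algorithm computes the admissible vector $p^0_v=\max_u\Gamma_{vu}\in[1,U^n]$. It satisfies $\sum_v|b_v|p^0_v\le\Omega$. The {\em extended game} has a new agent $o$ with $b_o=w_o=2\Omega^4$. For each $v\in V$ it has an arc $ov$ of gain $\varepsilon/p^0_v$ and an arc $vo$ of gain $\varepsilon$. Now every node has a path to an agent.

With $p^0_o=\varepsilon$, the vector $p^0$ is admissible and all arcs $ov$ are tight. So every nonempty closed set contains $o$. At the scale $T=\varepsilon/4$, the terms $Tw_v$ total at most $\Omega$, while $b_op^0_o=2\Omega$. Hence $(T,p^0)$ is safe. Dividing $T$ and $p^0$ by $3\Omega$ gives a safe pair with all balances at most 1. This is our {\em initial pair}.

\begin{lemma}\label{lem.feas}
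Let $x$ and $p>0$ satisfy (K1)--(K3) in the extended game. In $O(m+n\log n)$ operations they yield a solution of the original game with its prices, or a proof of infeasibility.
\end{lemma}

\begin{proof}
Summing (K3) gives $b_op_o+\sum_{v\in V}b_vp_v=w_o+w(V)\in[b_o,3b_o/2]$. The arcs $ov$ give $\sum_{v\in V}|b_v|p_v\le b_op_o/2$. Hence $2/3\le p_o\le3$.

Call an interval $(t,Ut]$ a {\em gap} if it contains no $p_v$ with $v\in V$. No original arc goes from below a gap to above it, and no tight original arc goes from above it to below it. For every $t$, one of the $n+1$ intervals $(tU^k,tU^{k+1}]$ with $0\le k\le n$ is a gap.

{\bf Case 1:} $o$ sends flow. Every node receiving this flow has price at least $p_o/\varepsilon>\Omega^2$. Choose a gap inside $(\Omega,\Omega^2]$, and let $H\subseteq V$ be the set of nodes above it. Let $\pi$ equal $p$ on $H$ and zero elsewhere. Then $\pi$ satisfies (K1).

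Let $C$ be a connected component of the tight arcs inside $H$. No flow leaves $C$, and flow enters it only from $o$. By (K3), $\sum_{v\in C}b_vp_v\le w(C)\le nU$, and the first inequality is strict if flow enters. Fix $a\in C$. A spanning tree of $C$ shows that the ratios $p_v/p_a$, $v\in C$, have a common denominator of at most $U^{n-1}$. So if $\sum_{v\in C}b_vp_v$ were positive, it would be at least $\Omega U^{1-n}>nU$. Hence $b\cdot\pi\le0$, strictly if $H$ contains no agent. Thus $\pi$ is a proof of infeasibility.

{\bf Case 2:} $o$ sends no flow. Discard the flow into $o$, which only increases the $y_v$ for $v\in V$. Then $y_v\le p^0\cdot y\le p^0\cdot b\le\Omega$, with sums over $V$, so every agent has $p_v\ge1/\Omega$. A node that sent flow to $o$ has price $\varepsilon p_o\le\Omega^{-2}$. Choose a gap inside $(\Omega^{-2},\Omega^{-1})$, and set all prices below it to zero. Conditions (K1)--(K3) now hold in the original game.
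\end{proof}

\section{Details of the Algorithm}\label{sec.alg}

It remains to minimize $F$ for the extended game. From now on $n$ is a fixed upper bound on the number of nodes, and we may take it larger than any absolute constant. Put
\[ \Lambda=\lceil\log_2n\rceil,\qquad K=50\Lambda,\qquad Q=5Kn,\qquad M=2Qn,\qquad \eta=\frac1{18n},\qquad \sigma=\frac65 . \]
We assume $\Lambda\ge6$ and $Q\le n^2$. The following holds between the steps of the algorithm, as Lemma~\ref{lem.inv} will show.

\medskip\noindent
{\bf Invariant:} $(T,p)$ is safe, $\ \sum_v\max(e_v,K)\le Q$, \ and $|D_v|\le M$ for all $v$.
\medskip

A node $v$ is {\em stiff} if $Tw_v\ge30M$. By the Invariant, a stiff node has $b_v>0$. A node is {\em marked} if $D_v\le-\eta$, or if $b_vp_v\ge\eta$ and it is not stiff. A node that is neither stiff nor marked is {\em small}; it satisfies $-\eta<D_v\le b_vp_v<\eta$. The state is {\em quiet} if
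\begin{itemize}
\item every marked node is non-stiff and has $e_v\ge1$, and
\item every unmarked node has no incident flow and has $D_v\le K$.
\end{itemize}

\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
{\bf Algorithm 1.} Start from the initial pair and $f=0$. Repeat the following {\em iteration}.
\begin{enumerate}
\item While some link has $f_{uv}>Q$, contract it.
\item If the state is quiet, perform a jump (Section~\ref{sec.jump}). The jump may return a minimizer and halt.
\item Remove all flow that enters unmarked nodes.
\item Perform a phase (Section~\ref{sec.phase}).
\end{enumerate}
\end{minipage}}
\end{center}

The flow is kept {\em tidy}: it is integral, its support is a forest, and no node has both inflow and outflow. Suppose an integral flow uses $O(n)$ links, and at most two nodes have both inflow and outflow. It can be made tidy in $O(n\log n)$ time without changing $\nabla f$. At each of the two nodes, pair incoming with outgoing flow greedily, replace the paired flow by flow on the concatenated links, and drop loops. The support is now bipartite, and its cycles are cancelled using dynamic trees \cite{ST}.

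To {\em contract} a link $uv$, substitute $\Gamma_{uv}p_v$ for $p_u$ in $F$ and in (K1). This merges $u$ and $v$ into a new node of price $p_v$, supply $b_v+\Gamma_{uv}b_u$ and weight $w_u+w_v$. Its balance is $D_u+D_v$ and its surplus is $e_u+e_v$. We then tidy the flow. Closed sets of the new network come from closed sets of the old one, so safety is preserved. By Lemma~\ref{lem.abundant} the minimum of $F$ is unchanged, so a minimizer for the new network expands to one for the old.

\subsection{Details of a phase}\label{sec.phase}

A phase is an advance by the factor $\sigma$. Throughout it, the symbols $T,p,D,e$ and the words marked and stiff refer to its start. We first choose a {\em threshold} $L\in\{9\Lambda+12k:0\le k\le\Lambda\}$ such that
\begin{equation}\label{eq.tier}
|\{v\text{ marked}:L-6<e_v\le L+6\}|\ \le\ |\{v\text{ marked}:e_v\le L-6\}| .
\end{equation}
Such an $L$ exists. Otherwise, as $k$ increases by one, the count on the right goes from some $N$ to at least $2N+1$, and there would be at least $2^{\Lambda+1}-1>n$ marked nodes. Note that $2L+6\le K$.

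The phase consists of {\em rounds} $t=0,1,\ldots$ with thresholds $L_t=L-4t$. It ends after the first round in which no flow is sent.

A round starts with admissible prices $s\in[p,\sigma p]$ and a tidy flow $f$ on the links of $s$. In round 0, $s=p$. The round raises a price vector $q$ and modifies a flow $g$, starting from $q=s$ and $g=f$. Define
\[ d_v=p_v\Bigl(b_v-\frac{\sigma Tw_v}{q_v}\Bigr),\qquad \alpha_v=\frac{p_v}{s_v}\in[1/\sigma,1],\qquad h_v=d_v+\alpha_v\nabla g_v . \]
We call $h_v$ the {\em level} of $v$. When $q=s$, it is the surplus of $v$ at scale $\sigma T$, multiplied by $p_v/s_v$. The quantity $d_v$ is continuous and nondecreasing in $q_v$. It equals $D_v$ when $v$ is capped, that is, when $q_v=\sigma p_v$.
\begin{itemize}
\item A marked node is {\em full} if $h_v\ge L_t+2$. It is {\em short} if it is uncapped and $h_v<L_t$.
\item An unmarked node is {\em full} if $h_v\ge L_t+2$, or if $\nabla g_v>0$ and $d_v\ge-\eta$. It is {\em short} if it is uncapped, $h_v<L_t$, and at least one of $\nabla g_v<0$ and $d_v<-\eta$ holds.
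\end{itemize}
No node is both full and short. With $g$ fixed, let $\overline q_v$ be the least price in $[q_v,\sigma p_v]$ at which $v$ is full or capped. Let $\underline q_v$ be the least price in that interval at which $v$ is not short.

The {\em residual graph} consists of the arcs of the network and, for each $g_{uv}>0$, a reverse arc $vu$ of gain $q_v/q_u=1/\Gamma_{uv}$. A positive vector {\em fits} $g$ if it satisfies (K1) on the residual graph. This means that it is admissible and that $g$ is supported on its links.

\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
{\bf Algorithm 2 (A round).}
\begin{enumerate}
\item[(a)] Replace $q$ by the greatest vector that fits $g$ and is at most $\overline q$.
\item[(b)] If no node is short, go to (d).
\item[(c)] Choose a short node $v$ that maximizes $\underline q_v/q_v$. Send one unit to $v$ along a tight residual path from a full or capped node. Tidy $g$ and go to (a).
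\item[(d)] Put $\lambda_v=q_v/s_v$. Round each $\lambda_ug_{uv}$ up or down, as in Lemma~\ref{lem.convert}, to obtain the next flow $f$. The next vector $s$ is $q$.
\end{enumerate}
\end{minipage}}
\end{center}

Step (a) is one run of Dijkstra's algorithm, with multiplicative lengths $q_u/(\gamma_{uv}q_v)\ge1$ and initial labels $\overline q_v/q_v\ge1$. It lowers no price. Afterwards every node is reached by a tight residual path from a full or capped node, which provides the path in Step (c).

Sending a unit subtracts 1 from $g$ for each reverse arc of the path. For each maximal run of forward arcs, it adds 1 on the link joining the ends of the run. Only the first node, the {\em sender}, and the last node, the {\em receiver}, change their net inflow. Only they can acquire both inflow and outflow. Let $A_t$ be the number of units sent in round $t$.

\begin{lemma}\label{lem.round}
The following hold during Steps (a)--(c) of round $t$.
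\begin{enumerate}
\item[(i)] A node that is not short never becomes short. A short node does not become full by receiving one unit.
\item[(ii)] A node whose price has risen, or which has received a unit, has $h_v\le L_t+2$. The level of any other node has not increased.
\item[(iii)] An unmarked node with $\nabla g_v>0$ has $d_v\le-\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Neither a price rise nor a receipt makes a node short. After sending, a node is capped, or has level at least $L_t+1$, or is unmarked with $\nabla g_v\ge0$ and $d_v\ge-\eta$. In each case it is not short. After a receipt, the level is below $L_t+1$. If the receiver is unmarked and now has $\nabla g_v>0$, then it was short with $\nabla g_v\ge0$, so $d_v<-\eta$. Hence it is not full.

(ii) A price stops rising once the node is full, a receipt leaves the level below $L_t+1$, and sending lowers the level.

(iii) This holds at the start of the phase, by Step 3 of Algorithm 1. Receipts preserve it, as shown in (i). Price rises preserve it by the definition of full. Step (d) changes neither $d_v$ nor the support of the flow.
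\end{proof}

\begin{lemma}\label{lem.first}
In round 0, no node both sends and receives, and every sender has level at least $L+1$ after sending. If $v$ sends $k_v$ units, then $k_v\le(e_v-L-1)^+$. In particular $A_0\le Q$.
\end{lemma}

\begin{proof}
For the proof only, keep a vector $r$, initially $\sigma p$. After Step (a), replace $r$ by $\max(r,q)$. Before sending to $v$ in Step (c), replace $r$ by $\min(r,\theta q)$, where $\theta=\underline q_v/q_v>1$. We claim that $q\le r\le\sigma p$, that $r$ fits $g$, and that no node would be short at the prices $r$.

Both updates preserve the claim, the second because $\theta q\ge\underline q$. After the second update, $r_v=\underline q_v=\theta q_v$. The ratio $r/q$ is at most $\theta$, and it is nonincreasing along the chosen path, which is tight for $q$. So it equals $\theta$ on the whole path. The path is therefore tight for $r$, and $r$ fits the new flow. The sender is not short at $q$, hence not at $r$. This proves the claim.

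We have also shown that each sender $a$ has $q_a<r_a$. So it is uncapped, and hence full.

A node that has sent is never short again, so it does not receive later. Suppose $v$ sends for the first time after having received. Let $\ell$ be the value of $\underline q_v$ at its last receipt, when $r_v=\ell$. The value $r_v$ can increase only by becoming equal to $q_v$, and this equality then persists. So $q_v<r_v\le\ell$ when $v$ sends. At this price $v$ would be short without its last unit. By Lemma~\ref{lem.round}(i) it is not full, a contradiction.

An unmarked sender thus always has $\nabla g_v\le0$. So every sender has level at least $L+2$ before sending. After sending $k_v$ units its level is at most $e_v-k_v$, because $d_v\le D_v$.
\end{proof}

\begin{lemma}\label{lem.convert}
Step (d) can be carried out so that the following holds. There is a flow $\tilde g$ with the same support as $g$ and with $|\nabla\tilde g_v-\nabla g_v|<1$ for all $v$, and $\nabla\tilde g_v=\nabla g_v$ if $\lambda_v=1$. Put $\tilde h_v=d_v+\alpha_v\nabla\tilde g_v$. Then the level of $v$ after Step (d) is $\tilde h_v-\mu_v$, where $\mu_v\ge0$, $\mu_v=0$ unless $v$ has inflow, and
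\[ \sum_v\mu_v\le2A_t\ln\sigma . \]
\end{lemma}

\begin{proof}
Write $f$ for the flow at the start of the round and $f^{\rm new}$ for the rounded flow. Put $\tilde g_{uv}=f^{\rm new}_{uv}/\lambda_u$. Rounding down gives an error $\tilde g_{uv}-g_{uv}$ in $(-1,0]$, and rounding up gives one in $[0,1)$. In both cases $f^{\rm new}_{uv}\ge g_{uv}$ and $\tilde g_{uv}\le2g_{uv}$.

Root each tree of the support and process its nodes from the top. At a node, the error on the parent link is already fixed. Round the links to its children one by one, down if the total error at the node is nonnegative and up otherwise. The total stays in $(-1,1)$. As $g$ is tidy, this total is $\pm(\nabla\tilde g_v-\nabla g_v)$.

If $g_{uv}>0$, then $uv$ is a link of $q$, and admissibility of $s$ gives $\lambda_u\le\lambda_v$. So the links at a node with $\lambda_v=1$ need no rounding. Step (d) replaces $\alpha_v$ by $\alpha_v/\lambda_v$, so the new level is $\tilde h_v-\mu_v$ with
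\[ \mu_v=\alpha_v\sum_u\tilde g_{uv}\,(1-\lambda_u/\lambda_v)\ \le\ 2\sum_ug_{uv}\ln(\lambda_v/\lambda_u). \]
Thus $\sum_v\mu_v\le2\sum_v\nabla g_v\ln\lambda_v$.

If $f_{uv}>0$, then $uv$ is a link of $s$, and admissibility of $q$ gives $\lambda_u\ge\lambda_v$. Hence $\sum_v\nabla f_v\ln\lambda_v\le0$. Finally, $\nabla g-\nabla f$ results from $A_t$ transfers of one unit, and $0\le\ln\lambda_v\le\ln\sigma$.
\end{proof}

\begin{lemma}\label{lem.repair}
For $t\ge1$ we have $A_t\le A_{t-1}/2$, and a node with outflow at the start of round $t$ receives nothing in it. The phase ends by round $2\Lambda+1$, and all its thresholds are at least 2.
\end{lemma}

\begin{proof}
Only nodes that are short at the start of round $t$ receive. Such a node $v$ was not short before the preceding Step (d), which preserves $d_v$, the price of $v$ and the sign of its net inflow. So its level was at least $L_t+4$, and it now exceeds $L_t+3-\mu_v$. Hence $\mu_v>3$, and $v$ has inflow. All its receipts precede its sends, and each raises its level by at least $1/\sigma$. It therefore receives at most $\lceil\sigma(\mu_v-3)\rceil\le\sigma\mu_v$ units. So $A_t\le(2\sigma\ln\sigma)A_{t-1}\le A_{t-1}/2$. The rest follows from $A_0\le n^2$ and $L\ge9\Lambda$.
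\end{proof}

Let $(T',p',f')$ be the state after the phase, and let $h'_v$ be the final level. Then $D'_v=\rho_vd_v$ and $e'_v=\rho_vh'_v$.

\begin{lemma}\label{lem.phase}
A phase has the following properties.
\begin{enumerate}
\item[(i)] $e'_v\le\max(e_v,K)$ for all $v$. If $\rho_v>1$, then $h'_v\le K/2$ and $e'_v\le K$. Moreover $h'_v\le\max(\tilde h_v,L-1)$, where $\tilde h$ is taken from round 0.
\item[(ii)] An uncapped marked node has $e'_v\ge1$. An unmarked node with inflow in $f'$ has $D'_v\le-\eta$.
\item[(iii)] $(T',p')$ is safe, $\sum_v(D'_v)^+\le M$, and $|D'_v|\le M$ for all $v$.
\item[(iv)] If $v$ is stiff, or is unmarked and has outflow in $f'$, then $\rho_v\ge1.1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemmas~\ref{lem.round}(ii) and~\ref{lem.convert}, round $t$ leaves a level of at most $L_t+3$ if it raises the node's price. In any case it leaves at most the larger of $L_t+3$ and the previous level. The initial level is at most $e_v$. Also $L+3\le K/2$, and $L_t+3\le L-1$ for $t\ge1$.

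(ii) The last round sends nothing, so it has $\mu=0$, and its Step (d) lowers levels by less than 1. An uncapped marked node had level at least 2 before that step. The second statement follows from Lemma~\ref{lem.round}(iii).

(iii) Let $v$ be uncapped and unmarked. It is not short before the last Step (d). So either its level is then at least 2, which gives $e'_v\ge1$, or $\nabla f'_v\ge0$ and $D'_v\ge-\sigma\eta$. Thus every uncapped node has $e'_v\ge-1/(2n)$, and one with $e'_v<1/2$ has no incident flow and is not full. A nonempty closed set of such nodes could have its prices raised by a small common factor, contradicting the maximality in Step (a). Lemma~\ref{lem.transfer} gives safety.

At the start of the phase, the flow uses at most $n-1$ links and is at most $Q$ on each. So $\sum_vD_v^+\le\sum_ve_v^++Q(n-1)\le Qn$. By (\ref{eq.mono}), $\sum_v(D'_v)^+\le\sigma Qn\le M$. Since $D'(V)\ge0$, the negative parts obey the same bound.

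(iv) For stiff $v$, part (iii) gives $\rho_v\ge(\sigma Tw_v-M)/(Tw_v+M)\ge35/31$. An uncapped unmarked node with outflow has $D_v\ge d_v\ge2$, since it was not short. So it is not small, and hence it is stiff.
\end{proof}

\subsection{Details of a jump}\label{sec.jump}

For stiff $v$, the term of $F$ belonging to $v$ is minimized at $z_v=w_v/b_v$. The following number measures how far these values are from being admissible:
\[ \delta^*=\max_{a,v\text{ stiff}}\ \min(w_a,w_v)\Bigl(\frac{\Gamma_{av}z_v}{z_a}-1\Bigr)\ \ge0 . \]
It is taken to be 0 if no node is stiff.

\begin{lemma}\label{lem.delta}
We have $T\delta^*\le3M$. In $O((m+n\log n)\log n)$ operations one can find $\delta\in[0,\delta^*]$ such that
\begin{equation}\label{eq.delta}
\Gamma_{av}z_v/z_a\le(1+\delta/w_a)(1+\delta/w_v)\qquad\text{for all stiff $a,v$.}
\end{equation}
\end{lemma}

\begin{proof}
Put $\tau=M/(T\min(w_a,w_v))\le1/30$. A stiff node has $p_v=Tz_v(1+D_v/(Tw_v))$. So $p_a\ge\Gamma_{av}p_v$ gives $\Gamma_{av}z_v/z_a\le(1+\tau)/(1-\tau)\le1+3\tau$. This is the first claim.

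Start with $\delta=0$. Call a walk between stiff nodes {\em bad} if its gain, in place of $\Gamma_{av}$, violates (\ref{eq.delta}). Increasing $\delta$ creates no bad walks. The following procedure takes a subgraph and a set $W$ of stiff nodes in it, and eliminates the bad walks of the subgraph with both ends in $W$.

If $|W|\le1$ there are none. Otherwise split $W$ into halves $W_1$ and $W_2$, with the smaller weights in $W_1$. For a pair with one node in each half, $\min(w_a,w_v)$ is the weight of the node in $W_1$. So one forward and one backward search from $W_2$ find the maximum, over these pairs and within the subgraph, of the expression defining $\delta^*$. Raise $\delta$ to this value if it is larger. Now no walk between the halves is bad.

Let $V_i$ be the set of nodes on bad walks with both ends in $W_i$. It is found by a forward and a backward search from $W_i$. The sets $V_1$ and $V_2$ are disjoint. Indeed, if two such walks met, exchanging their final parts would give two walks between the halves. The product of the two violated inequalities shows that one of these would be bad. Recurse on the subgraphs induced by $V_1$ and $V_2$, with the sets $W_i\cap V_i$.

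The recursion has depth at most $\Lambda$, and the subgraphs at each depth are disjoint. Each search is a run of Dijkstra's algorithm with the lengths $p_u/(\gamma_{uv}p_v)\ge1$.
\end{proof}

Now let the state be quiet. Compute $\delta$, and compute $\hat p_v=\min_{a\text{ marked}}p_a/\Gamma_{av}$, which may be infinite. Let $S^*$ be the supremum of the numbers $S>0$ such that
\begin{description}
\item[(J1)] $STw_v\le\eta$ for every non-stiff $v$;
\item[(J2)] $ST\delta\le\eta$;
\item[(J3)] $Sp_v\le\hat p_v$ for every stiff $v$;
\item[(J4)] $|b_v|\min(Sp_v,\hat p_v)\le8\eta$ for every small $v$.
\end{description}

Suppose $S^*=\infty$. By (J1) all agents are stiff. Every node has a path to an agent, so by (J3) no node is marked. By (J4) all non-stiff nodes have $b_v=w_v=0$, and by (J2) $\delta=0$. The admissible vector $p^*_v=\max_{a\text{ stiff}}\Gamma_{va}z_a$ then agrees with $z$ on the stiff nodes, so it minimizes every term of $F$. The algorithm returns it and halts.

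If $S^*<2$, the jump changes nothing. Otherwise it chooses $S\in[S^*/2,S^*]$, as specified in Section~\ref{sec.size}, keeps the flow, and sets $T'=ST$ and
\begin{equation}\label{eq.jump}
p'_v=\min\Bigl\{Sp_v,\ \ \hat p_v,\ \ \min_{a\text{ stiff}}\frac{T'w_a+K}{b_a\Gamma_{av}}\Bigr\}.
\end{equation}
This is the greatest admissible vector that is at most $Sp$, is at most $p$ on marked nodes, and gives $D'_a\le K$ on stiff nodes. One run of Dijkstra's algorithm computes it.

\begin{lemma}\label{lem.jump}
A jump that does not halt is an advance to a safe pair. It leaves the prices of marked nodes unchanged, and it gives $D'_v\le K$ for unmarked nodes. Moreover
\begin{equation}\label{eq.far}
T'\ge S^*T/2,\qquad p'_v\ge\min(S^*p_v/4,\ \hat p_v)\quad\text{for all $v$.}
\end{equation}
\end{lemma}

\begin{proof}
This is clear if $S^*<2$. Otherwise, $p$ satisfies the bounds that define $p'$, so $p'\ge p$, with equality on marked nodes. All flow runs between marked nodes, so it still runs on links.

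We check the hypotheses of Lemma~\ref{lem.transfer}. By (J1), a marked node has $e'_v\ge1-\eta$. By (J1) and (J4), a small node has $-1/(2n)=-9\eta\le e'_v\le8\eta$. If $v$ is stiff and uncapped, then by (J3) the minimum in (\ref{eq.jump}) is attained by some stiff $a$. By (J2) and (\ref{eq.delta}),
\[ p'_v\ge\frac{T'z_a(1+\delta/w_a)}{\Gamma_{av}}\ge\frac{T'z_v}{1+\delta/w_v}, \]
so $e'_v\ge-T'\delta\ge-\eta$. By the maximality of $p'$, a nonempty closed set of uncapped nodes contains a marked node or a stiff node with $e'_v=K$. This proves safety.

Finally, a stiff node $a$ has $b_ap_a\le Tw_a+K\le2Tw_a$. So the third term in (\ref{eq.jump}) is at least $Sp_v/2$, which gives (\ref{eq.far}).
\end{proof}

\section{Running Time Analysis}\label{sec.time}

All bounds below hold for every finite initial part of a run, so they also prove termination. Fewer than $2n$ nodes ever exist. By (\ref{eq.mono}), each of the inequalities
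\[ Tw_v\ge30M,\qquad b_vp_v\ge\eta,\qquad D_v\le-\eta, \]
once true, stays true as long as $v$ exists. An {\em event} is a contraction, or one of these inequalities becoming true for a node. There are $O(n)$ events, and a node changes between marked and unmarked only at an event.

\begin{lemma}\label{lem.inv}
Step 3 removes the inflow of a node at most $3n$ times in all. The Invariant always holds.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem.phase}(ii), a node treated in Step 3 has just been created or has just ceased to be marked. The latter happens at most once per node, when it becomes stiff.

The sum $\sum_v\max(e_v,K)$ is initially at most $Kn$. Contractions, jumps and phases do not increase it. Suppose Step 3 removes $k$ units entering $v$. Since $D_v>-1$, the term of $v$ falls by at least $k-K-1$, while the other terms rise by at most $k$ in total. So the sum never exceeds $Kn+3n(K+1)\le Q$.

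Safety has been checked for each step. After a phase, $\sum_vD_v^+\le M$, and contractions do not increase this sum. After a jump all flows are at most $Q$, so the sum is at most $Qn$. Together with $D(V)\ge0$ this gives $|D_v|\le M$.
\end{proof}

\subsection{Two measures of progress}

For a phase, let $\mathrm{out}_v$ be the outflow of $v$ in the final flow $f'$. Define
\[ P=\sum_{v\text{ marked}}\ln\rho_v,\qquad R=\sum_{v\text{ unmarked}}\min(\mathrm{out}_v,K). \]

\begin{lemma}\label{lem.P}
The sum of $P$ over all phases is $O(n\log n)$.
\end{lemma}

\begin{proof}
Once $D_v\le-\eta$, every advance multiplies $|D_v|$ by at least $\rho_v$, and $|D_v|$ never exceeds $M$. Once $b_vp_v\ge\eta$, every advance multiplies $b_vp_v$ by $\rho_v$, and $b_vp_v\le31M$ while $v$ is not stiff. So each node contributes $O(\log(M/\eta))=O(\log n)$.
\end{proof}

\begin{lemma}\label{lem.phi}
The sum of $R$ over all phases is $O(Kn\log n)$.
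\end{lemma}

\begin{proof}
Let $\Phi=\sum_v\chi(D_v)$, where $\chi$ is the nondecreasing function
\[ \chi(t)=\begin{cases}t&t\le0,\\ 0&0\le t\le2K,\\ t-2K-2K\ln(t/2K)&t\ge2K.\end{cases} \]
For $|t|\le M$ we have $0\le t-\chi(t)=O(K\log n)$. Since $D(V)\ge0$, it follows that $\Phi\ge-O(Kn\log n)$. Initially $\Phi\le0$, and a contraction raises $\Phi$ by $O(K\log n)$. A jump does not raise $\Phi$, because it can increase $D_v$ only when $0<D_v<D'_v\le K$.

Consider a phase, and put $\beta_v=1-1/\rho_v$. By (\ref{eq.mono}), the term of $v$ rises by at most $\chi(D'_v)-\chi(D'_v/\rho_v)$. This is at most $\beta_vD'_v$. It is also at most $\beta_v(D'_v-2K)^+$, because $\chi'(t)=(1-2K/t)^+$ for $t>0$. If $\beta_v>0$, then $D'_v\le K-\nabla f'_v$ by Lemma~\ref{lem.phase}(i).

So every term rises by at most $\beta_v(K-\nabla f'_v)$. If $v$ is unmarked and has no inflow in $f'$, its term rises by at most
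\[ \beta_v(\mathrm{out}_v-K)^+=\beta_v\bigl(-\nabla f'_v-\min(\mathrm{out}_v,K)\bigr), \]
and $\beta_v\ge1/11$ when $\mathrm{out}_v>0$, by Lemma~\ref{lem.phase}(iv). Every link $uv$ of $p'$ has $\rho_u\le\rho_v$, so $\sum_v\beta_v\nabla f'_v\ge0$. An unmarked node with inflow in $f'$ has undergone an event. Since $\beta_v\le\ln\rho_v$,
\[ \Phi'-\Phi\le-R/11+KP+K\cdot(\text{number of events in the phase}). \]
Summing over the phases and using Lemma~\ref{lem.P} completes the proof.
\end{proof}

\subsection{The number of augmentations}

Let $\phi(t)$ be $0$ for $t\le0$, be $t^2$ for $0\le t\le K$, and be $2Kt-K^2$ for $t\ge K$. It is convex, nondecreasing and $2K$-Lipschitz. We use the potential
\[ \Psi=\sum_{v\text{ marked}}\phi(e_v)+\sum_{v\text{ unmarked}}\phi(\max(e_v,K)). \]

\begin{lemma}\label{lem.psi}
Every phase has $A_0\le\Psi-\Psi'+O(K^2P+KR)$, where $\Psi'$ is evaluated with the marks from the start of the phase.
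\end{lemma}

\begin{proof}
Let $f$ be the flow at the start of the phase. Let $g$ and $h$ be the flow and levels just before Step (d) of round 0, and let $\tilde g$ and $\tilde h$ be as in Lemma~\ref{lem.convert}. Recall that $v$ sends $k_v$ units in round 0, so $A_0=\sum_vk_v$.

Put $\bar\phi(t)=\phi(t)-2Lt+L^2$. This function is convex and $2K$-Lipschitz, and it equals $(t-L)^2$ on $[0,K]$. For marked $v$ put $\Delta_v=\bar\phi(e_v)-\bar\phi(\tilde h_v)$. Let $\xi_v$ be $1$ if $e_v\le L-6$, be $-1$ if $L-6<e_v\le L+6$, and be $0$ otherwise. By (\ref{eq.tier}), $\sum_v\xi_v\ge0$. We consider three cases.

{\bf Case 1:} $h_v>L+2$. By Lemma~\ref{lem.round}(ii), $v$ kept its price and received nothing. So $\tilde h_v=h_v\le e_v-k_v$. Hence $\xi_v\le0$ and $\Delta_v\ge k_v\ge k_v+9\xi_v$.

{\bf Case 2:} $L\le h_v\le L+2$. Then $\bar\phi(\tilde h_v)\le9$. By Lemma~\ref{lem.first}, $k_v\le(e_v-L-1)^+$. If $\xi_v=1$, then $k_v=0$ and $\bar\phi(e_v)\ge36$. If $\xi_v=-1$, then $\bar\phi(e_v)=(e_v-L)^2\ge k_v$. If $\xi_v=0$, then $\bar\phi(e_v)\ge6(e_v-L)\ge k_v+9$. So again $\Delta_v\ge k_v+9\xi_v$.

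{\bf Case 3:} $h_v<L$. Then $v$ is capped and $k_v=0$, so $e_v\le h_v<L$. Hence $\bar\phi(h_v)\le\bar\phi(e_v)$ and $\Delta_v\ge-2K\ge k_v+9\xi_v-(2K+9)$.

At most $P/\ln\sigma$ nodes fall under Case 3. Therefore
\begin{equation}\label{eq.gain}
\sum_{v\text{ marked}}k_v\ \le\ \sum_{v\text{ marked}}\bigl(\phi(e_v)-\phi(\tilde h_v)\bigr)+2L\sum_{v\text{ marked}}(\tilde h_v-e_v)+O(KP).
\end{equation}

Let $Y$ be the set of unmarked nodes with outflow in $g$. It contains every unmarked sender. Since $d_v\le D_v$ and net inflows sum to zero,
\[ \sum_{v\text{ marked}}(\tilde h_v-e_v)\le\sum_{v\text{ unmarked}}(\nabla f_v-\nabla\tilde g_v)\le\sum_{v\in Y}(k_v+1). \]
Here we used that an unmarked node outside $Y$ has $\nabla f_v\le0\le\nabla\tilde g_v$. With (\ref{eq.gain}) and $2L+1\le K$, this gives
\begin{equation}\label{eq.A0}
A_0\le\sum_{v\text{ marked}}\bigl(\phi(e_v)-\phi(\tilde h_v)\bigr)+K\sum_{v\in Y}(k_v+1)+O(KP).
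\end{equation}

It remains to pass from round 0 to the end of the phase. In Cases 1 and 2 we have $\tilde h_v\ge L-1$, so $h'_v\le\tilde h_v$ by Lemma~\ref{lem.phase}(i). In Case 3 the same lemma gives $\phi(h'_v)\le\phi(\tilde h_v)+K^2$. It also gives
\[ \phi(e'_v)-\phi(h'_v)\le(\rho_v^2-1)K^2/4\le K^2\ln\rho_v . \]
So the first sum in (\ref{eq.A0}) is at most the decrease of the marked part of $\Psi$, plus $O(K^2P)$.

A node $v\in Y$ receives nothing after round 0, by Lemma~\ref{lem.repair}, and Step (d) never decreases a flow. So $\mathrm{out}_v\ge\max(k_v,1)$. As $k_v\le e_v^+$, we obtain
\[ k_v+1\le2\min(\mathrm{out}_v,K)+(e_v-K)^+ . \]
By Lemma~\ref{lem.phase}(iv) and (i), $e'_v\le K$, so the term of $v$ in $\Psi$ falls by $2K(e_v-K)^+$. No other unmarked term rises. So the second term in (\ref{eq.A0}) is at most the decrease of the unmarked part of $\Psi$, plus $2KR$.
\end{proof}

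\begin{lemma}\label{lem.aug}
The algorithm sends $O(n\log^3n)$ units in all.
\end{lemma}

\begin{proof}
We have $\Psi\ge0$ always, and $\Psi\le K^2n$ initially. Each term of $\Psi$ is within $2K^2$ of $2K\max(e_v,K)$, so a contraction or a change of mark raises $\Psi$ by $O(K^2)$. A removal in Step 3 raises it by at most $2K(K+1)$, by the computation in Lemma~\ref{lem.inv}. With the marks held fixed, a jump does not raise $\Psi$, by Lemma~\ref{lem.jump}. Lemmas~\ref{lem.P}, \ref{lem.phi} and~\ref{lem.psi} now bound the sum of $A_0$ over all phases by $O(K^2n\log n)$. By Lemma~\ref{lem.repair}, the later rounds at most double this.
\end{proof}

\subsection{The number of iterations}

\begin{lemma}\label{lem.iter}
There are $O(n\log n)$ jumps and $O(n\log^2n)$ iterations.
\end{lemma}

\begin{proof}
Consider a jump that does not halt. One of (J1)--(J4) determines $S^*$. We apply (\ref{eq.far}) in each case, ignoring the last $O(\log n)$ iterations of the run.

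If it is (J1), some non-stiff $v$ has $T'w_v\ge\eta/2$. Each phase multiplies the scale by $\sigma$, so within $O(\log n)$ iterations $v$ becomes stiff or is contracted.

If it is (J2), then $T'\delta^*\ge\eta/2$. Without a contraction $\delta^*$ cannot decrease. By Lemma~\ref{lem.delta}, a contraction occurs within $O(\log n)$ iterations.

If it is (J4), some small $v$ has $|b_v|p'_v\ge2\eta$, so the jump itself causes an event.

If it is (J3), there are a stiff $v$ and a marked $a$ with $\Gamma_{av}p'_v\ge p_a/4$. Suppose no event occurs up to the end of the next 22 phases. By Lemma~\ref{lem.phase}(iv), they multiply the price of $v$ by at least $1.1^{22}>8$. By admissibility, the price of $a$ at least doubles. Jumps do not change it, so these phases have a total $P$ of at least $\ln2$.

An iteration has at most one jump. The bound on events and Lemma~\ref{lem.P} therefore give $O(n\log n)$ jumps.

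Now suppose a phase has $P<\ln1.1$ and $R=0$, and no event occurs in it or in the following Step 1. By Lemma~\ref{lem.phase}, its marked nodes are neither stiff nor capped, and they end with $e'_v\ge1$. Its unmarked nodes end with no incident flow and with $D'_v\le K$. So the next iteration finds the state quiet and performs a jump. By Lemmas~\ref{lem.P} and~\ref{lem.phi}, only $O(n\log^2n)$ phases are not of this kind.
\end{proof}

\subsection{The size of the numbers}\label{sec.size}

It remains to choose $S$ in a jump. Starting from 2, square repeatedly until the result exceeds $S^*$, but at most $n\Lambda^2$ times. If $S^*$ is exceeded, a binary search with these squares finds the largest power of two that is at most $S^*$, and this is $S$. Otherwise take $S=S^*$ and call the jump {\em exceptional}. The choice takes $O(n\log^2n)$ operations.

\begin{lemma}\label{lem.size}
All numbers computed have size polynomial in the input size.
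\end{lemma}

\begin{proof}
Call a number {\em short} in this proof if its size is bounded by a fixed polynomial in the input size. Two original nodes that have been merged are joined by an undirected path of tight original arcs. So the data of every contracted network are short. Hence so are all $\Gamma_{uv}$, all $z_v$, and $\delta$.

Flows are integers bounded by $n^{O(1)}$. Indeed, the total flow is at most $Qn$ when a phase starts, and an augmentation adds at most 1. Each of the $O(\log n)$ executions of Step (d) multiplies it by at most $\sigma$ and adds at most $n$.

The scale and the prices never decrease, the ratios $p_v/T$ never increase, and a stiff node has $p_v/T\ge z_v/2$. Inspecting (J1)--(J4), we see that $\log S^*$ is polynomially bounded whenever $S^*$ is finite. Hence the factor $S$ of an ordinary jump is short. Also, if an exceptional jump ever occurs, then $2^{n\Lambda^2}\le\log_2S^*$ is polynomial in the input size.

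Consider a stretch of the run without exceptional jumps. Each iteration multiplies $T$ by short numbers. A price computed in Step (a) is some $\overline q_a$ times a short number. The value $\overline q_a$ is $q_a$, or $\sigma p_a$, or the solution of one of
\[ \frac{\sigma Tw_a}{\overline q_a}=b_a+\frac{\nabla g_a}{s_a}-\frac{L_t+2}{p_a},\qquad
\frac{\sigma Tw_a}{\overline q_a}=b_a+\frac{\eta}{p_a}. \]
So each new reciprocal price is an affine function of at most two earlier reciprocal prices. Its coefficients are formed from the scale and short numbers by $O(1)$ operations. The same holds in (\ref{eq.jump}). Each update thus multiplies a common denominator of all reciprocal prices by the denominators of $O(n)$ such coefficients. Reciprocal prices never exceed their initial values, and there are $n^{O(1)}$ updates. Therefore the sizes within the stretch are at most $n^{O(1)}$ times the largest size at its start, plus a polynomial in the input size.

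If no jump is exceptional, we are done. An exceptional jump multiplies sizes by $O(1)$ and adds a polynomial term. Over $O(n\log n)$ stretches the total factor is $2^{O(n\Lambda^2)}$, which in this case is polynomial in the input size. All other numbers arise from prices, scales and short numbers by $O(1)$ operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Algorithm 1 halts by Lemmas~\ref{lem.aug} and~\ref{lem.iter}, and it returns a minimizer for the last contracted network. Undoing the contractions gives a minimizer of $F$ for the extended game. One max-flow computation and Lemma~\ref{lem.feas} then produce the output.

Round $t$ executes Step (a) $A_t+1$ times, and only the last round of a phase has $A_t=0$. So Step (a) is executed $O(n\log^3n)$ times in all. Each execution takes $O(m+n\log n)$ operations \cite{FT}. The same bound covers tidying, a contraction, the choice of a threshold, and Step (d), whose roundings are done by binary search. The jumps take $O(n\log^2n\,(m+n\log n))$ operations in all. The initial Bellman-Ford computation and the final max-flow computation \cite{ST} take $O((m+n)n\log n)$. The total is $O(n(m+n\log n)\log^3n)$, and Lemma~\ref{lem.size} bounds the size of the numbers.
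\end{proof}

\section{Discussion}

Theorem~\ref{thm.main} shows that disagreement utilities, unequal bargaining powers and the possibility of infeasibility can all be handled with nearly one shortest path computation per node. The natural comparison is Orlin's algorithm for uncapacitated minimum cost flow \cite{O93}, which uses $O(n\log n)$ such computations. Our count is larger by a factor of $\log^2n$, and we have not been able to remove it.

The extra factor is the $K^2$ in Lemma~\ref{lem.psi}. We need $K$ to be of order $\log n$ for two reasons: to have enough thresholds for (\ref{eq.tier}), and to leave room for the decreasing thresholds of the later rounds. Can the game be solved with $O(n\log n)$ shortest path computations? Within the present approach, this would require a way of paying for the rounding errors while each node holds only a constant surplus.

\begin{thebibliography}{JLSZ26}

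\bibitem[CLS21]{CLS} M.~B. Cohen, Y.~T. Lee and Z.~Song. Solving linear programs in the current matrix multiplication time. {\em Journal of the ACM}, 68(1), 2021.

\bibitem[FT87]{FT} M.~L. Fredman and R.~E. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. {\em Journal of the ACM}, 34(3), 1987.

\bibitem[GTV26]{GTV} J.~Garg, S.~Taherijam and V.~V. Vazirani. A strongly polynomial algorithm for Arctic auctions. arXiv:2604.24756, 2026.

\bibitem[GV23]{GV} J.~Garg and L.~A. V\'egh. A strongly polynomial algorithm for linear exchange markets. {\em Operations Research}, 71(2), 2023.

\bibitem[JLSZ26]{JLSZ} S.~Jiang, L.~Li, A.~Sidford and C.~Zhang. Two-sparse finite-sum optimization. arXiv:2612.06765, 2026.

\bibitem[Kal77]{Kalai} E.~Kalai. Nonsymmetric Nash solutions and replications of 2-person bargaining. {\em International Journal of Game Theory}, 6, 1977.

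\bibitem[LTF26]{LTF} Y.~Li, J.~Tang and C.~Fang. Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations. arXiv:2612.15390, 2026.

\bibitem[Nas50]{Nash} J.~F. Nash. The bargaining problem. {\em Econometrica}, 18, 1950.

\bibitem[Orl93]{O93} J.~B. Orlin. A faster strongly polynomial minimum cost flow algorithm. {\em Operations Research}, 41(2), 1993.

\bibitem[Orl10]{O10} J.~B. Orlin. Improved algorithms for computing Fisher's market clearing prices. In {\em Proceedings of STOC}, 2010.

\bibitem[OV20]{OV} N.~Olver and L.~A. V\'egh. A simpler and faster strongly polynomial algorithm for generalized flow maximization. {\em Journal of the ACM}, 67(2), 2020.

\bibitem[ST83]{ST} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. {\em Journal of Computer and System Sciences}, 26(3), 1983.

\bibitem[Tru77]{Tru} K.~Truemper. On max flows with gains and pure min-cost flows. {\em SIAM Journal on Applied Mathematics}, 32(2), 1977.

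\bibitem[Vaz10]{Vaz} V.~V. Vazirani. Rational convex programs, their feasibility, and the Arrow-Debreu Nash bargaining game. arXiv:1010.4280, 2010.

\bibitem[V\'eg14]{V14} L.~A. V\'egh. Concave generalized flows with applications to market equilibria. {\em Mathematics of Operations Research}, 39(2), 2014.

\bibitem[V\'eg16]{V16} L.~A. V\'egh. A strongly polynomial algorithm for a class of minimum-cost flow problems with separable convex objectives. {\em SIAM Journal on Computing}, 45(5), 2016.

\bibitem[V\'eg17]{V17} L.~A. V\'egh. A strongly polynomial algorithm for generalized flow maximization. {\em Mathematics of Operations Research}, 42(1), 2017.

\end{thebibliography}

\end{document}
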